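\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\newtheorem{definition}[theorem]{Definition}
\newenvironment{proof}{{\sc Proof}.}{\hfill$\Box$\bigskip}

\newcommand{\Hom}{\mathop{\rm Hom}\nolimits}
\newcommand{\End}{\mathop{\rm End}\nolimits}
\newcommand{\Ext}{\mathop{\rm Ext}\nolimits}
\newcommand{\Aut}{\mathop{\rm Aut}\nolimits}
\newcommand{\St}{{\rm St}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\FF}{\mathbb{F}}
\def\cO{{\mathcal{O}}}
\def\cF{{\mathcal{F}}}
\def\cY{{\mathcal{Y}}}

\begin{document}

\title{Derived equivalent $2$-adic blocks with non-isomorphic fusion systems}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

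\begin{abstract}
We show that the fusion system of a block defined over a complete discrete valuation ring of characteristic zero is not a derived invariant. The examples are principal blocks over $\ZZ_2$ of cyclic extensions of $PSL_2(r^4)\times C_{16}$, where $r\equiv 1 \pmod 4$. It follows that a single derived equivalence class can contain principal blocks with arbitrarily many different fusion systems.
\end{abstract}

\section{Introduction}

Let $p$ be a prime and let $\cO$ be a complete discrete valuation ring of characteristic zero whose residue field $k$ has characteristic $p$. The local structure of a block $B$ of $\cO G$ consists of a defect group $D$ and a fusion system $\cF$ on $D$. For the principal block $B_0(\cO G)$ these are a Sylow $p$-subgroup and the fusion system $\cF_D(G)$ given by conjugation in $G$. Donovan's conjecture predicts that $D$ determines $B$ up to finitely many Morita equivalence classes. Normal subgroups of $p$-power index were long a major obstacle to it, see~\cite{kk96,el20}, and a proof of the full conjecture has recently been announced~\cite{op26a,op26b}. This paper is about the opposite direction: how much of the local structure can be recovered from the algebra $B$? The following is a long-standing form of that problem; see~\cite{pu99,li18} for background.

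\begin{question}\label{question}
If two blocks are derived equivalent as $\cO$-algebras, must their fusion systems be isomorphic?
\end{question}

The answer is yes for group algebras of $p$-groups, by the theorems of Roggenkamp and Scott~\cite{rs87} and Weiss~\cite{we88}. Puig~\cite{pu99} proved that it is yes whenever the equivalence is a basic Rickard equivalence. This covers Rickard's splendid equivalences~\cite{ri96} and Morita equivalences with endopermutation source. Boltje and Perepelitsky~\cite{bp} reached the same conclusion for $p$-permutation equivalences. Over $k$ the answer is no, since Garc\'ia-Lucas, Margolis and del R\'io~\cite{gmr22} found non-isomorphic $2$-groups with isomorphic modular group algebras. By~\cite{rs87,we88}, such an example cannot lift to $\cO$.

We show that the answer is also no in characteristic zero.

\begin{theorem}\label{main:theorem}
Let $r$ be a prime power with $r\equiv 1\pmod 4$. Let $N=PSL_2(r^4)$, let $\varphi$ be the automorphism of $N$ which raises matrix entries to the $r$-th power, and let $A$ be cyclic of order $16$. For $\epsilon\in\{1,-1\}$ put
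\[
G_\epsilon=(N\times A)\rtimes\langle y\rangle,
\]
where $y$ has order $4$ and acts as $\varphi^\epsilon$ on $N$ and as the fifth power map on $A$. Then:
\begin{enumerate}[(i)]
\item the principal blocks of $\ZZ_2G_1$ and $\ZZ_2G_{-1}$ are derived equivalent as $\ZZ_2$-algebras;
\item their defect groups are isomorphic, but their fusion systems are not.
\end{enumerate}
\end{theorem}

For $r=5$ the defect groups have order $2^{10}$. A derived equivalence over $\ZZ_2$ survives extension of scalars~\cite{ri91}, so the theorem holds over every $\cO$ with $p=2$, ramified or not. Part (i) is a special case of the next result, in which the second factor is arbitrary.

\begin{theorem}\label{fibre:theorem}
With $N$ and $\varphi$ as above, let $L=N\rtimes\langle\varphi\rangle$, and define $\deg:L\to\ZZ/4$ by $\deg(N\varphi^i)=i$. Let $H$ be any finite group with a surjective homomorphism $\pi:H\to\ZZ/4$. Then the two groups
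\[
\{(g,h)\in L\times H:\deg g=\pi(h)\},\qquad \{(g,h)\in L\times H:\deg g=-\pi(h)\}
\]
have derived equivalent principal blocks over $\ZZ_2$.
\end{theorem}

Theorem~\ref{main:theorem} has the following consequences.

\begin{corollary}\label{main:cor}
Let $p=2$.
\begin{enumerate}[(i)]
\item There are derived equivalent principal blocks over $\cO$ between which there is no splendid Rickard equivalence, no basic Rickard equivalence and no $p$-permutation equivalence.
\item For every $m$ there are $m+1$ principal blocks over $\cO$ which are pairwise derived equivalent, have isomorphic defect groups, and have pairwise non-isomorphic fusion systems.
\end{enumerate}
\end{corollary}

The examples grow out of the situation studied by Eaton and Livesey in~\cite{el20}, an extension by the centralizer of a defect group. The automorphisms $\varphi$ and $\varphi^{-1}$ differ by $\sigma=\varphi^2$, which centralizes a Sylow $2$-subgroup of $N$. It is known that $\sigma$ is nevertheless visible $2$-locally (see~\cite{gl21}), and this is why the two fusion systems differ. On the principal block of $N$, however, $\sigma$ acts as an inner automorphism. As in~\cite{kk96,el20}, its effect on a crossed product is then recorded by one central unit. We exhibit two spherical twists of the principal block of $N$, each of which also alters the crossed product by a central unit. The main point is that the two twists together have exactly the same effect as $\sigma$.

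The description of block extensions by crossed products follows K\"ulshammer~\cite{ku95}, and the passage of tilting complexes to graded algebras follows Marcus~\cite{ma96}. Spherical twists are due to Seidel and Thomas~\cite{st01} and to Rouquier and Zimmermann~\cite{rz03}. We include proofs of the integral versions that we need.

Our equivalences are given by genuine complexes, and the construction uses $p=2$. We do not decide whether a \emph{Morita} equivalence over $\cO$ can change the fusion system, whether a derived equivalence over $\cO$ can change the defect group, or Question~\ref{question} for odd $p$.

Section~\ref{sec:twists} computes the effect of a spherical twist on a crossed product. Section~\ref{sec:psl} provides the central units and spherical complexes for $PSL_2(r^4)$. These are combined in Section~\ref{sec:reverse} to give Theorem~\ref{fibre:theorem}. The fusion systems are compared in Section~\ref{sec:fusion}, where Theorem~\ref{main:theorem} and Corollary~\ref{main:cor} are deduced.

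\section{Crossed products and spherical twists}\label{sec:twists}

From now on algebras are free of finite rank over $\ZZ_2$, unadorned tensor products are over $\ZZ_2$, and gradings are by $\ZZ/4$. A graded algebra is a \emph{crossed product} if it has a unit of degree $1$. For complexes of projective modules, $\Hom$ and $\End$ are taken in the homotopy category, and $\Hom^\bullet$ is the total Hom complex.

\begin{definition}
For graded algebras $\Lambda$ and $\Gamma$ put $\Lambda\#\Gamma=\bigoplus_i\Lambda_i\otimes\Gamma_i$. Write $\Lambda\approx\Lambda'$ if $\Lambda\#\Gamma$ and $\Lambda'\#\Gamma$ are derived equivalent over $\ZZ_2$ for every crossed product $\Gamma$.
\end{definition}

Clearly $\approx$ is an equivalence relation. In this section $b$ is a block of $\ZZ_2N$ for some finite group $N$, and $\varphi$ is an automorphism of $b$ with $\varphi^4=1$. Let $Z$ be the group of $\varphi$-fixed units of $Z(b)$. For $c\in Z$ define a crossed product
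\[
b(c)=b\oplus by\oplus by^2\oplus by^3,\qquad y\beta=\varphi(\beta)y\ \ (\beta\in b),\qquad y^4=c .
\]
Replacing $y$ by $ay$ gives an isomorphism of graded algebras
\begin{equation}\label{eq:fourth}
b(ca^4)\cong b(c)\qquad(a\in Z).
\end{equation}

\begin{lemma}\label{graded:lemma}
Let $X$ be a bounded complex of $b$-$b$-bimodules. Suppose that, as a complex of left modules, $X$ is a tilting complex and right multiplication gives an isomorphism $b\cong\End(X)^{\rm op}$. Let $\Psi$ be a $\ZZ_2$-linear chain automorphism of $X$ with $\Psi(\beta x\beta')=\varphi(\beta)\Psi(x)\varphi(\beta')$. Given $c\in Z$, let $c'\in b$ be such that $x\mapsto c\Psi^{-4}(x)$ is homotopic to $x\mapsto xc'$, as a map of complexes of left modules. Then $c'\in Z$ and $b(c)\approx b(c')$.
\end{lemma}

\begin{proof}
The map $x\mapsto c\Psi^{-4}(x)$ is a bimodule automorphism commuting with $\Psi$. Hence $c'$ is a central unit fixed by $\varphi$.

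Let $\Gamma$ be a crossed product, with unit $g$ of degree $1$, and put $\Lambda=b(c)\#\Gamma$. The complex $U_0=X\otimes\Gamma_0$ is a tilting complex for $\Lambda_0=b\otimes\Gamma_0$, and $\End(U_0)^{\rm op}=b\otimes\Gamma_0$. Let
\[
U=\Lambda\otimes_{\Lambda_0}U_0=\bigoplus_iU_i,\qquad U_i=(by^i\otimes_bX)\otimes\Gamma_i .
\]
The map $y^i\otimes x\mapsto\Psi^i(x)$ identifies $by^i\otimes_bX$ with $X$ as a complex of left modules, so $U_i\cong U_0$. By adjunction
\[
\Hom_\Lambda(U,U[j])=\bigoplus_i\Hom_{\Lambda_0}(U_0,U_i[j]),
\]
which vanishes for $j\neq0$. Also $U$ generates the category of perfect complexes over $\Lambda$, since $U_0$ does so over $\Lambda_0$. Thus $U$ is a tilting complex, and $\End_\Lambda(U)^{\rm op}$ is graded with degree zero part $b\otimes\Gamma_0$.

Define right operators on $b(c)\otimes_bX$ by
\[
(\ell\otimes x)\cdot\beta=\ell\otimes x\beta,\qquad(\ell\otimes x)\cdot y'=\ell y\otimes\Psi^{-1}(x).
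\]
They are well defined chain maps of left $b(c)$-modules. They satisfy $y'\beta=\varphi(\beta)y'$, and $y'^4$ is homotopic to $c'$. So $y'\otimes g$ acts on $U$ as an automorphism of degree $1$, and we obtain a homomorphism of graded algebras $b(c')\#\Gamma\to\End_\Lambda(U)^{\rm op}$. It is bijective in degree zero and its domain is a crossed product, so it is an isomorphism. Rickard's theorem~\cite{ri89} completes the proof.
\end{proof}

Call a bounded complex $Y$ of finitely generated projective $b$-modules \emph{spherical} if $\Hom(Y,Y[j])=0$ for $j\ne0$ and $\End(Y)$ is free of rank two over $\ZZ_2$. Put $Y^\vee=\Hom_b(Y,b)$, and let $X_Y$ be the cone of the evaluation map $Y\otimes Y^\vee\to b$. The next lemma is an integral form of the theorem on spherical twists~\cite{st01,rz03}.

\begin{lemma}\label{spherical:lemma}
If $Y$ is spherical, then $X=X_Y$ is a tilting complex of left $b$-modules, and right multiplication gives an isomorphism $b\cong\End(X)^{\rm op}$.
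\end{lemma}

\begin{proof}
Let $F=X\otimes_b-$ and let $F'=\Hom^\bullet_b(X,-)$ be its right adjoint. For a bounded complex $U$ of finitely generated projective modules, $FU$ is the cone of $Y\otimes\Hom^\bullet(Y,U)\to U$. Let $\cY$ be the thick subcategory generated by $Y$. The inclusion $b\to X$ induces maps $U\to FU$ and $F'U\to U$, both with cone in $\cY$. For the second map this uses $\Hom_{\ZZ_2}(Y^\vee,\ZZ_2)\cong Y$, which holds because $b$ is symmetric. The unit $\eta:U\to F'FU$ followed by $F'FU\to FU$ is the map $U\to FU$. Therefore the cone of $\eta$ lies in $\cY$.

Choose a chain map $f$ such that $1,f$ is a basis of $\End(Y)$. The inclusion $\ZZ_2\oplus\ZZ_2f\to\Hom^\bullet(Y,Y)$ is a homotopy equivalence. It follows that $u\mapsto u\otimes f-f(u)\otimes1$ is a homotopy equivalence $\iota:Y[1]\to FY$. In the same way, $\Hom^\bullet(Y,FU)$ is the cone of the composition map
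\[
\Hom^\bullet(Y,Y)\otimes\Hom^\bullet(Y,U)\to\Hom^\bullet(Y,U),
\]
and $g\mapsto1\otimes gf-f\otimes g$ is a homotopy equivalence from $\Hom^\bullet(Y,U)[1]$ to this cone. Up to sign this is the map $g\mapsto F(g)\iota$. So $F$ induces bijections $\Hom(Y,U[j])\to\Hom(FY,FU[j])$ for all $j$. By adjunction there are no non-zero maps from shifts of $Y$ to the cone of $\eta$. As this cone lies in $\cY$, it is zero.

Hence $F$ is fully faithful, which gives the required description of $\Hom(X,X[j])=\Hom(Fb,Fb[j])$. Finally, the thick subcategory generated by $X=Fb$ contains $FY\cong Y[1]$, and so it contains $b$.
\end{proof}

For a central element $c$ and an irreducible character $\chi$ of $b$, write $c_\chi$ for the scalar by which $c$ acts in $\chi$.

\begin{proposition}\label{twist:prop}
Let $Y$ be spherical. Suppose that the homology of $\QQ_2\otimes Y$ consists of two absolutely simple modules, with distinct characters $\chi_+$ and $\chi_-$. Let $\psi$ be a $\ZZ_2$-linear chain automorphism of $Y$ with $\psi(\beta u)=\varphi(\beta)\psi(u)$. Let $e_+$ and $e_-$ be the scalars by which $\psi^4$ acts on the two simple modules, and put $\rho=e_+/e_-$. Then for every $c\in Z$ we have $b(c)\approx b(c')$, where $c'\in Z$ is given by
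\[
c'_{\chi_+}=\rho\,c_{\chi_-},\qquad c'_{\chi_-}=\rho^{-1}c_{\chi_+},\qquad c'_\chi=c_\chi\quad(\chi\neq\chi_\pm).
\]
\end{proposition}

\begin{proof}
Let $\Psi$ act on $b$ as $\varphi$, and on $Y\otimes Y^\vee$ by $u\otimes h\mapsto\psi(u)\otimes\varphi h\psi^{-1}$. These maps commute with evaluation, so they define an automorphism of $X_Y$. By Lemma~\ref{spherical:lemma} we may apply Lemma~\ref{graded:lemma}, and it remains to identify $c'$.

Extend scalars to an algebraic closure of $\QQ_2$, and write $V_\chi$ for the simple module with character $\chi$ and $V_\pm=V_{\chi_\pm}$. Evaluation maps $V_+\otimes V_+^*$ and $V_-\otimes V_-^*$ isomorphically onto the corresponding simple factors of $b$. So the homology of $X_Y$ consists of $V_-\otimes V_+^*$, $V_+\otimes V_-^*$, and $V_\chi\otimes V_\chi^*$ for $\chi\ne\chi_\pm$. On these $\Psi^4$ acts as $\rho^{-1}$, $\rho$ and $1$ respectively. Comparing $c\Psi^{-4}$ with right multiplication by $c'$ gives the formula.
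\end{proof}

\section{The principal block of $PSL_2(r^4)$}\label{sec:psl}

For the rest of the paper $r$, $N$, $\varphi$ and $L$ are as in the introduction. Put
\[
q=r^2,\qquad Q=r^4,\qquad\sigma=\varphi^2,\qquad b=B_0(\ZZ_2N).
\]
Let $2^n$ be the $2$-part of $Q-1$. Then $n\ge4$, and the $2$-parts of $|N|$, $q-1$ and $r-1$ are $2^n$, $2^{n-1}$ and $2^{n-2}$. Since $L/N$ is a $2$-group, $B=B_0(\ZZ_2L)$ has the same identity element as $b$. Graded by $\deg$, it is the crossed product $b(1)$.

We use the following standard facts; see~\cite{bo11} for the characters and~\cite{er77,er90} for the modules. The irreducible characters of $b$ are:
\begin{itemize}
\item the trivial character $1$ and the Steinberg character $\St$, of degree $Q$;
\item two rational-valued characters $\xi_1,\xi_2$ of degree $(Q+1)/2$, which differ only on the two classes of non-trivial unipotent elements;
\item the principal series characters $\chi_\theta=\chi_{\theta^{-1}}$ of degree $Q+1$, where $\theta$ is a character of $\FF_Q^\times$ of $2$-power order with $\theta(-1)=1$ and $\theta^2\ne1$.
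\end{itemize}
There are three simple modules $S_0,S_1,S_2$, where $S_0$ is trivial and $S_i$ has Brauer character $\xi_i-1$ for $i=1,2$. They are self-dual and defined over $\FF_2$. Their projective covers $P_0,P_1,P_2$ over $\ZZ_2$ have characters
\begin{equation}\label{eq:proj}
1+\xi_1+\xi_2+\St+2\Sigma,\qquad\xi_1+\St+\Sigma,\qquad\xi_2+\St+\Sigma,
\end{equation}
where $\Sigma$ is the sum of the distinct $\chi_\theta$. For $i=1,2$ the module $P_i/2P_i$ is uniserial, and its second Loewy layer is $S_0$.

The automorphism $\varphi$ fixes both unipotent classes. So it fixes $1$, $\St$, $\xi_1$, $\xi_2$ and each $S_i$, and it permutes the $\chi_\theta$. We write $(a_1,a_2,a_3,a_4;a_5)$ for the central element of $\QQ_2\otimes b$ which acts as $a_1,a_2,a_3,a_4$ in $1,\St,\xi_1,\xi_2$ and as $a_5$ in every $\chi_\theta$. Note that an element of $Z(b)$ is a unit if it acts as a unit in every irreducible character.

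\begin{lemma}\label{centre:lemma}
Let $a_1,\dots,a_5\in\ZZ_2^\times$. If $a_1\equiv a_2\equiv a_3\equiv a_4\pmod{2^n}$ and $a_5\equiv a_1\pmod{2^{n-1}}$, then $(a_1,a_2,a_3,a_4;a_5)\in Z$.
\end{lemma}

\begin{proof}
The idempotent of a character $\chi$ is $e_\chi=\chi(1)|N|^{-1}\sum_g\chi(g^{-1})g$. So $2^ne_\chi\in b$ for $\chi=\St,\xi_1,\xi_2$. Since $Q+1$ is even and $\Sigma$ is integer-valued, $2^{n-1}$ times the sum of the distinct $e_{\chi_\theta}$ also lies in $b$. Hence the given element lies in $Z(b)$. It is a unit and is fixed by $\varphi$.
\end{proof}

Let $\tau\in B$ be the image of the sum of the $N$-conjugates of $\sigma$. As $\varphi$ centralizes $\sigma$, the element $\tau$ is central in $B$. It has degree $2$.

\begin{lemma}\label{tau:lemma}
For a suitable numbering of $\xi_1$ and $\xi_2$ we have $\tau^2=\lambda^2$, where
\[
\lambda=\left(\frac{q(q^2+1)}2,\ \frac{q^2+1}2,\ q^2,\ q;\ \frac{q(q+1)}2\right).
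\]
In particular $\tau$ is a unit.
\end{lemma}

\begin{proof}
The centralizer of $\sigma$ in $N$ is $PGL_2(q)$, of index $q(q^2+1)/2$. If $\tilde\chi$ extends $\chi$ to $N\langle\sigma\rangle$, then $\tau$ acts in $\tilde\chi$ as $q(q^2+1)\tilde\chi(\sigma)/(2\chi(1))$. It therefore suffices to find extensions of $\St,\xi_1,\xi_2,\chi_\theta$ whose values at $\sigma$ are $q,q,1,q+1$.

Let $\theta$ be any character of $\FF_Q^\times$ of $2$-power order with $\theta(-1)=1$. Its order divides $2^{n-1}$, so $\theta^q=\theta$. Let $I(\theta)$ be the space of complex functions $f$ on $\FF_Q^2\setminus\{0\}$ with $f(av)=\theta(a)f(v)$ for $a\in\FF_Q^\times$. It affords $1+\St$ if $\theta=1$, affords $\xi_1+\xi_2$ if $\theta$ has order two, and affords $\chi_\theta$ otherwise. The action of $\sigma$ on coordinates extends $I(\theta)$ to $N\langle\sigma\rangle$. Take a basis of functions supported on single lines. Exactly $q+1$ lines are fixed by $\sigma$, and each contains a fixed non-zero vector, so $\sigma$ has trace $q+1$. This deals with $\St$ and $\chi_\theta$.

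Now let $\theta$ have order two, and define an operator on $I(\theta)$ by
\[
(Jf)(v)=\sum_{\det(v,v')=1}f(v').
\]
It commutes with $N$ and with $\sigma$, and its trace is zero. In $(J^2f)(v)$ the term $f(-v)=f(v)$ occurs $Q$ times, and $f(v'')$ occurs once for each $v''\notin\FF_Qv$. The latter terms sum to zero on each line, so $J^2=Q$. Hence $J$ acts as $q$ on one irreducible summand and as $-q$ on the other, and $\sigma$ preserves both summands.

The diagonal entry of $\sigma J$ at the line $\FF_Qv$ is zero if that line is fixed by $\sigma$. Otherwise it is $\theta(\delta)$, where $\delta=\det(\sigma(v),v)$. As $\delta^q=-\delta$, all these $\delta$ lie in one coset of $\FF_q^\times$, a subgroup on which $\theta$ is trivial. So $\sigma J$ has trace $\pm(q^2-q)$. The traces of $\sigma$ on the two summands thus have sum $q+1$ and difference $\pm(q-1)$. They are $q$ and $1$.
\end{proof}

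We fix this numbering, and turn to the two spherical complexes.

\begin{lemma}\label{Y:lemma}
There are spherical complexes $Y_1$ and $Y_2$, each with an automorphism $\psi$ as in Proposition~\ref{twist:prop}, for which $(\chi_+,\chi_-)$ is $(1,\St)$ and $(\xi_1,\xi_2)$ respectively.
\end{lemma}

\begin{proof}
Both complexes have the form $Y^{-1}\stackrel d\to Y^0$. Let $Y_1$ be a minimal projective presentation of the trivial lattice $\ZZ_2$. We have $\Ext^1(S_0,S_0)=0$ as $N$ is perfect. For $i=1,2$, duality and the structure of $P_i$ show that $\Ext^1(S_0,S_i)$ has dimension one. So $Y_1$ is $P_1\oplus P_2\to P_0$. Since $\Hom(P_1\oplus P_2,\ZZ_2)=0$, every map $Y^{-1}\to Y^0$ factors through $d$. Minimal presentations are unique up to isomorphism and the trivial lattice is $\varphi$-stable, so $\psi$ exists.

Let $Y_2$ be $P_2\stackrel d\to P_1$, where $d$ is chosen so that its image modulo $2$ is as large as possible. As $P_1/2P_1$ is uniserial, this image contains the image modulo $2$ of every map $P_2\to P_1$. By projectivity and Nakayama's lemma, $\Hom(P_2,P_1)=d\circ\End(P_2)$. So again every map $Y^{-1}\to Y^0$ factors through $d$. Choose $\varphi$-semilinear automorphisms $\psi_i$ of $P_i$. Then $\psi_1d\psi_2^{-1}$ is another generator of the non-zero module $\Hom(P_2,P_1)$ over the local ring $\End(P_2)$. It is therefore $dh$ for a unit $h$, and $\psi=(h\psi_2,\psi_1)$ is as required.

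Let $Y$ be either complex and put $\overline Y=Y/2Y$. The factorization property gives $\Hom(\overline Y,\overline Y[1])=0$. As $b/2b$ is symmetric, $\Hom(\overline Y,\overline Y[-1])$ is dual to this space, and also vanishes. So $\Hom^\bullet(Y,Y)$ is a complex of free $\ZZ_2$-modules whose reduction has cohomology only in degree zero. Its own cohomology is then free and concentrated in degree zero. By~(\ref{eq:proj}) the character of $Y^0$ minus that of $Y^{-1}$ is $1-\St$ for $Y_1$ and $\xi_1-\xi_2$ for $Y_2$. Taking Euler characteristics shows that $\End(Y)$ has rank two. Thus $Y$ is spherical. Since $\End(\QQ_2\otimes Y)$ has dimension two, the homology of $\QQ_2\otimes Y$ affords exactly $\chi_+$ in degree $0$ and $\chi_-$ in degree $-1$.
\end{proof}

The next lemma is where the relation $\varphi^2=\sigma$ enters.

\begin{lemma}\label{rho:lemma}
For both $Y_1$ and $Y_2$, the number $\rho$ of Proposition~\ref{twist:prop} lies in $1+2^n+2^{n+1}\ZZ_2$.
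\end{lemma}

\begin{proof}
Put $\alpha=\tau\sigma^{-1}$, a unit of $b$. As $\tau$ is central in $B$, conjugation by $\alpha$ induces $\sigma$ on $b$, and $\alpha^2=\tau^2=\lambda^2$. Hence $\psi^2$ and multiplication by $\alpha$ are both $\sigma$-semilinear chain automorphisms of $Y$. So $\psi^2=\alpha h$ for a $b$-linear chain automorphism $h$, and
\[
\psi^4=\alpha^2h^2=\lambda^2h^2 .
\]

Let $h_+,h_-\in\ZZ_2^\times$ be the scalars by which $h$ acts on the homology of $\QQ_2\otimes Y$. An endomorphism of a projective $\ZZ_2N$-module is a relative trace from the trivial subgroup, so its trace over $\ZZ_2$ is divisible by $2^n$. The alternating sum of the traces of $h$ therefore gives
\[
h_+\chi_+(1)\equiv h_-\chi_-(1)\pmod{2^n}.
\]
In both cases $\chi_+(1)$ and $\chi_-(1)$ are odd and congruent modulo $2^n$. So $h_+\equiv h_-\pmod{2^n}$.

In both cases Lemma~\ref{tau:lemma} gives $\lambda_{\chi_+}/\lambda_{\chi_-}=q$. Hence $\rho=(qh_+/h_-)^2$, where $qh_+/h_-\equiv1+2^{n-1}\pmod{2^n}$. The result follows.
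\end{proof}

\section{Reversing the grading}\label{sec:reverse}

Let $B^{\rm rev}$ be the algebra $B$ with the grading $(B^{\rm rev})_i=B_{-i}$.

\begin{proposition}\label{reverse:prop}
$B\approx B^{\rm rev}$.
\end{proposition}

\begin{proof}
The unit $\varphi\tau$ has degree $3$ in $B$, so degree $1$ in $B^{\rm rev}$. It induces $\varphi$ on $b$, and $(\varphi\tau)^4=\tau^4=\lambda^4$. Thus $B^{\rm rev}\cong b(\lambda^4)$.

On the other hand, applying Proposition~\ref{twist:prop} first to $Y_1$ and then to $Y_2$ gives
\[
B=b(1)\approx b(c),\qquad c=(\rho_1,\rho_1^{-1},\rho_2,\rho_2^{-1};1),
\]
where $\rho_1,\rho_2\in1+2^n+2^{n+1}\ZZ_2$ by Lemma~\ref{rho:lemma}. By~(\ref{eq:fourth}) it is enough to show that $c\lambda^{-4}$ is the fourth power of an element of $Z$.

As $n\ge4$, we may write $\rho_i=v_i^4$ with $v_i\in1+2^{n-2}+2^{n-1}\ZZ_2$. Then $c\lambda^{-4}=a^4$, where
\[
a=(a_1,a_2,a_3,a_4;a_5)=(v_1,v_1^{-1},v_2,v_2^{-1};1)\,\lambda^{-1}.
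\]
Put $w=1+2^{n-1}$. Modulo $2^n$ we have $w^2\equiv1$ and
\[
v_i^2\equiv q\equiv(q^2+1)/2\equiv w .
\]
So $v_i^{-1}\equiv wv_i$, and the first four entries of $\lambda$ are congruent to $1,w,1,w$. The last entry of $\lambda$ is congruent to $1+2^{n-2}$ modulo $2^{n-1}$. Therefore
\[
a_1\equiv a_2\equiv v_1,\quad a_3\equiv a_4\equiv v_2\pmod{2^n},\qquad a_5\equiv v_1\pmod{2^{n-1}} .
\]
If $v_2\equiv v_1\pmod{2^n}$, then $a\in Z$ by Lemma~\ref{centre:lemma}, as required.

Otherwise $v_2\equiv wv_1\pmod{2^n}$. Let $\kappa$ be the image in $b$ of the sum of all involutions of $N$. These form a single class of size $Q(Q+1)/2$. On this class $1,\St,\xi_1,\xi_2$ take the value $1$, and each $\chi_\theta$ takes the value $\pm2$. So $\kappa\in Z$, and $\kappa$ agrees with
\[
\kappa_0=\left(\frac{Q(Q+1)}2,\ \frac{Q+1}2,\ Q,\ Q;\ Q\right)
\]
except for signs at the $\chi_\theta$. In particular $\kappa^4=\kappa_0^4$. The entries of $\kappa_0$ are congruent to $w,w,1,1,1$ modulo $2^n$, so $a\kappa_0^{-1}\in Z$ by Lemma~\ref{centre:lemma}. Hence $a^4=(\kappa a\kappa_0^{-1})^4$ is again the fourth power of an element of $Z$.
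\end{proof}

\noindent{\sc Proof of Theorem}~\ref{fibre:theorem}.
Grade $\ZZ_2H$ by $\pi$. The subgroup $\ker\pi$ has index $4$ in $H$, and $N\times\ker\pi$ is normal of index $4$ in each of the two groups in the statement. Passing to a normal subgroup of $2$-power index does not change the principal block idempotent. So $\Gamma=B_0(\ZZ_2H)$ is a crossed product, and the two principal blocks are $B\#\Gamma$ and $B^{\rm rev}\#\Gamma$. They are derived equivalent by Proposition~\ref{reverse:prop}.\hfill$\Box$

\section{The fusion systems of $G_1$ and $G_{-1}$}\label{sec:fusion}

We regard $N$ and $PGL_2(Q)$ as groups of fractional linear transformations of $\FF_Q\cup\{\infty\}$, and $\varphi$ as the permutation $u\mapsto u^r$. Choose $\zeta\in\FF_Q^\times$ of order $2^n$, and for $j\in\ZZ$ define
\[
m:u\mapsto\zeta u,\qquad x=m^2,\qquad z:u\mapsto-u,\qquad s_j:u\mapsto\zeta^{2j}/u .
\]
Then $D_0=\langle x,s_0\rangle$ is a $\varphi$-invariant Sylow $2$-subgroup of $N$. It is dihedral with centre $\langle z\rangle$, and its non-central involutions are the $s_j$. We have $s_j=m^js_0m^{-j}$ and $s_ls_j=x^{l-j}$. The element
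\[
t=x^{(1-r)/2}
\]
has order $4$ and commutes with $\varphi$, and $m^j\varphi m^{-j}=t^j\varphi$.

Let $V_j=\langle z,s_j\rangle$. The four-group $V_0$ is self-centralizing in $PGL_2(Q)$. Its normalizer there is the group $S_4$ generated by $u\mapsto\sqrt{-1}\,u$ and $u\mapsto(u+1)/(u-1)$. Since $r\equiv1\pmod4$, this group lies in $PGL_2(r)\le N$ and is centralized by $\varphi$. Conjugating by $m^j$, we see that $N_N(V_j)\cong S_4$ is centralized by $t^j\varphi$.

Now fix $\epsilon$. Let $D_\epsilon=(D_0\times A)\rtimes\langle y\rangle$, a Sylow $2$-subgroup of $G_\epsilon$, and let $\cF_\epsilon=\cF_{D_\epsilon}(G_\epsilon)$. Put
\[
y_j=t^{\epsilon j}y,\qquad K_j=A\langle y_j\rangle\le D_\epsilon .
\]
Each $y_j$ has order $4$, acts on $A$ as the fifth power map, and acts on $N$ as $(t^j\varphi)^\epsilon$. By definition,
\begin{equation}\label{eq:sign}
y_ly_j^{-1}=t^{\epsilon(l-j)}=(s_ls_j)^{\epsilon(1-r)/2}.
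\end{equation}
We show that the sign $\epsilon$ in this relation can be read off from $\cF_\epsilon$.

\begin{lemma}\label{K:lemma}
\begin{enumerate}[(i)]
\item Let $R_j=C_{D_\epsilon}(V_j)$. Then $K_j$ is the set of elements of $R_j$ fixed by every element of odd order in $\Aut_{\cF_\epsilon}(R_j)$.
\item If $l-j$ is odd, then $K_j\cap K_l=A$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The group $K_j$ is a complement to $N$ in $G_\epsilon$ and centralizes $N_N(V_j)$. Hence $N_{G_\epsilon}(V_j)=N_N(V_j)\times K_j$ and $R_j=V_j\times K_j$. As $V_j=R_j\cap N$, we have $N_{G_\epsilon}(R_j)=N_{G_\epsilon}(V_j)$. So the non-trivial elements of odd order in $\Aut_{\cF_\epsilon}(R_j)$ are induced by the elements of order $3$ in $N_N(V_j)$. These centralize $K_j$ and fix no involution of $V_j$.

(ii) Suppose $Ay_j^i=Ay_l^{i'}$. Reducing modulo $N\times A$ gives $i\equiv i'\pmod4$. Then $t^{\epsilon(l-j)i}\in A\cap N=1$, so $4$ divides $i$.
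\end{proof}

\noindent{\sc Proof of Theorem}~\ref{main:theorem}.
Part (i) is Theorem~\ref{fibre:theorem} for $H=A\rtimes C_4$, where the generator of $C_4$ acts as the fifth power map.

Since $q\equiv1\pmod{2^{n-1}}$, the automorphism $\sigma$ centralizes $D_0$. So $\varphi$ and $\varphi^{-1}$ agree on $D_0$, and $D_1\cong D_{-1}$.

Suppose that $\gamma:D_1\to D_{-1}$ is an isomorphism carrying $\cF_1$ to $\cF_{-1}$. We have $O^2(G_\epsilon)=N$. By the hyperfocal subgroup theorem~\cite{pu00}, the subgroup $D_\epsilon\cap O^2(G_\epsilon)=D_0$ is determined by $\cF_\epsilon$. Hence $\gamma(D_0)=D_0$. As $s_0$ and $s_1$ are involutions generating $D_0$, we have $\gamma(s_0)=s_j$ and $\gamma(s_1)=s_l$ with $l-j$ odd. Thus $\gamma(V_0)=V_j$ and $\gamma(V_1)=V_l$. Lemma~\ref{K:lemma} now gives
\[
\gamma(K_0)=K_j,\qquad\gamma(K_1)=K_l,\qquad\gamma(A)=A,
\]
where the groups on the right are formed in $G_{-1}$.

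The fifth power map has order $4$ in $\Aut(A)$. So $Ay_j$ is exactly the set of elements of $K_j$ which induce this map on $A$, and likewise for $K_l$. It follows that $\gamma(y_0)\in Ay_j$ and $\gamma(y_1)\in Ay_l$. Relation~(\ref{eq:sign}) in $G_{-1}$ then gives
\[
\gamma(y_1y_0^{-1})\in Ay_ly_j^{-1}=At^{-(l-j)},
\]
whereas the same relation in $G_1$ gives
\[
\gamma(y_1y_0^{-1})=\gamma(s_1s_0)^{(1-r)/2}=(s_ls_j)^{(1-r)/2}=t^{l-j}.
\]
Therefore $t^{2(l-j)}\in A\cap N=1$. This is impossible, because $t$ has order $4$ and $l-j$ is odd.\hfill$\Box$

\bigskip

\noindent{\sc Proof of Corollary}~\ref{main:cor}.
Derived equivalences between algebras that are free over $\ZZ_2$ are compatible with extension of scalars and with tensor products~\cite{ri91}. In particular $B_0(\cO G_1)$ and $B_0(\cO G_{-1})$ are derived equivalent.

(i) An equivalence of any of the listed kinds between these two blocks would, after enlarging $\cO$ if necessary, give $\cF_1\cong\cF_{-1}$ by~\cite{pu99,bp}.

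(ii) The principal blocks of the groups $G_1^{\,i}\times G_{-1}^{\,m-i}$, for $0\le i\le m$, are pairwise derived equivalent and have isomorphic defect groups. Their fusion systems are $\cF_1^{\,i}\times\cF_{-1}^{\,m-i}$. By Oliver's theorem~\cite{ol22}, a saturated fusion system is a product of indecomposable ones, and the factors are unique up to isomorphism and order. If two different values of $i$ gave isomorphic fusion systems, then each indecomposable factor would have the same multiplicity in $\cF_1$ as in $\cF_{-1}$. This would give $\cF_1\cong\cF_{-1}$, contrary to Theorem~\ref{main:theorem}.\hfill$\Box$

\end{document}
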